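\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Unstable and Galloping Viscous Shock Waves for the One-Dimensional Compressible Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stability and time-decay rates toward Riemann wave patterns of an ideal gas are known when the shocks are weak. It has remained open whether this restriction is only technical. We show that it cannot be removed when the viscosity depends on the temperature. For every $\gamma>1$ and every shock whose Mach number satisfies
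\[
M^2\ge(\gamma+3)/2,
\]
we construct a positive real-analytic viscosity $\mu(\theta)$ with the following property. For all sufficiently small heat conductivities $\kappa\ge0$, the viscous profile is spectrally unstable, and it is nonlinearly unstable modulo translations, even under perturbations of zero mass. The number of unstable eigenvalues can be made arbitrarily large. For $\kappa>0$ the same gas carries time-periodic shock waves, which join the end states of a Lax shock and never approach its viscous profile. We also construct an unstable viscous shock for the isentropic system with a decreasing, nonconvex pressure. The proof uses level-set variables in which the derivative of the viscosity drops out of the eigenvalue problem, a concentration limit with an explicit Evans function, and an equivariant degree argument.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}
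We study the Navier--Stokes equations of an ideal polytropic gas on the line, written in the mass coordinate:
\begin{equation}\label{NSF}
\begin{cases}
v_t-u_x=0,\\[2pt]
u_t+p_x=\Bigl(\dfrac{\mu(\theta)u_x}{v}\Bigr)_x,\\[6pt]
E_t+(pu)_x=\Bigl(\dfrac{\kappa\theta_x+\mu(\theta)uu_x}{v}\Bigr)_x,
\end{cases}
\qquad p=\frac{(\gamma-1)\theta}{v},\qquad E=\theta+\frac{u^2}{2}.
\end{equation}
The unknowns are the specific volume $v>0$, the velocity $u$ and the temperature $\theta>0$. The specific heat is normalized to one, $\gamma>1$, the viscosity $\mu$ is smooth and positive, and $\kappa\ge0$ is a constant. We also consider the isentropic system
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=(\mu(v)u_x)_x,\qquad p'<0,\quad\mu>0.
\end{equation}
We write $U=(v,u,E)$, respectively $U=(v,u)$. The initial data tend to constant states $U_\pm$ as $x\to\pm\infty$.

The guiding expectation is that the solution approaches the Riemann solution with end states $U_\pm$, each discontinuity being replaced by its viscous counterpart. For rarefaction waves this was established in \cite{MN86,LX,MN92,NYZ}. He, Huang, Liu and Xu \cite{HHLX} recently obtained algebraic rates toward weak rarefaction waves of \eqref{NS}, for a convex pressure and an arbitrary smooth positive viscosity. Their $L^p$ method was carried over to systems of viscous conservation laws in \cite{HHLX2}. For \eqref{NSF} with constant coefficients, Kang, Vasseur and Wang \cite{KVW} proved the stability of generic weak Riemann patterns. Rates toward weak shocks and composite waves were then found in \cite{CW,Chen}.

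To extend this theory to all Riemann data, one needs the stability of viscous shocks of arbitrary strength. There is good evidence for it. Weak shocks are spectrally stable for any transport coefficients \cite{HZ}. For \eqref{NS} with a convex pressure, shocks of every strength are stable under small zero-mass perturbations, whatever the viscosity law \cite{VY,HH}. For the ideal gas, the inviscid shock is always stable, the viscous profile exists and is unique \cite{Gil}, and the computations of \cite{HLZ} for constant coefficients found no unstable eigenvalue. One might therefore expect that, as for rarefaction waves, the form of the viscosity plays no role.

We prove that this is false. Every ideal-gas shock with Mach number $M\ge\sqrt{(\gamma+3)/2}$ has an unstable viscous profile for a suitable $\mu(\theta)$ and small $\kappa$ (Theorem~\ref{thm1}). For a diatomic gas this covers all $M\ge1.49$. For such a gas no convergence to the viscous wave pattern holds in general, with any shift or at any rate. Indeed, as the Mach number increases from one, time-periodic shock waves bifurcate from the family of profiles (Theorem~\ref{thm2}). For \eqref{NS} we show that the convexity assumption in \cite{VY,HH} cannot be dropped (Theorem~\ref{thm3}).

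The instability is hard to detect by the usual tools. It is invisible at low frequency, where the Evans function is governed by the stable inviscid problem. It is also absent at high frequency, where viscosity dominates. We reach the intermediate range by giving $\mu$ a tall narrow peak at a temperature $\theta_1$ inside the shock layer. The layer then splits into two thin compressions separated by a long, almost rigid slab. A fluctuation of the leading compression changes the density of the particles that enter the slab. This density determines how long they stay there, so it acts on the trailing compression after a delay. The resulting stress is transmitted back through the slab at once. The gain of this loop exceeds one when the shock is strong enough.

The linearized equations contain $\mu'$, which is very singular in this limit. We remove it by measuring the perturbation relative to the displaced level sets of the temperature. The viscosity then enters only through the time that a particle spends at each state, and the limit can be taken in the sense of measures. The limiting Evans function is
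\[
a_0+a_1\Lambda+(b_0+b_1\Lambda)e^{-\Lambda},
\]
and it has infinitely many unstable zeros when $b_1>a_1>0$. Heat conduction is restored by a norm-continuous perturbation of an operator pencil. To obtain periodic solutions we need neither a simple nor a transversal crossing of eigenvalues. Analyticity in the Mach number gives an isolated crossing, which suffices for a degree argument.

We mention the closest earlier work. Mascia and Zumbrun \cite{MZ1,MZ2} reduced the nonlinear stability of large shocks to a spectral condition. Large perturbations of weak isentropic shocks are treated in \cite{ZZ}, and shocks for some nonconvex pressures in \cite{KM,MM}. Barker, Freist\"uhler and Zumbrun \cite{BFZ} gave numerical evidence of oscillatory viscous instability for an artificial equation of state. Texier and Zumbrun \cite{TZ} and Sandstede and Scheel \cite{SS} proved Hopf bifurcation theorems for viscous shocks, assuming a simple transversal crossing. To our knowledge, neither instability nor time-periodic shocks had been proved to occur for \eqref{NSF}. The delay mechanism resembles that of the square-wave model of detonation \cite{Erp}, although here there is no reaction and no heat release. We use Grenier's scheme \cite{Gre} for nonlinear instability and Ize's theorem \cite{Ize,IV} for bifurcation.

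Section~\ref{sec2} describes the profiles and states the theorems. Section~\ref{sec3} reformulates the eigenvalue problem, and Section~\ref{sec4} computes the concentration limit. Heat conduction is added in Section~\ref{sec5}. Theorems~\ref{thm1} and \ref{thm3} are proved in Section~\ref{sec6}, and Theorem~\ref{thm2} in Section~\ref{sec7}.

\section{Shock profile and main results}\label{sec2}
Let $w$ be the Lagrangian sound speed, so that $w^2=\gamma p/v$ for \eqref{NSF} and $w^2=-p'(v)$ for \eqref{NS}. We consider a Lax shock of speed $s>0$ moving into the state $U_+$. Thus $w_+<s<w_-$, and the Mach number is $M=s/w_+>1$.

\subsection{Viscous shock profile}
The substitution $(x,v,p,\mu,\kappa)\mapsto(x/s,sv,p/s,\mu/s,\kappa/s)$ preserves \eqref{NSF} and $M$. Using it and a Galilean transformation, we assume
\[
s=1,\qquad u_+=0
\]
whenever a single shock is considered, that is, everywhere except in Theorem~\ref{thm2} and Section~\ref{sec7}. We put $\tau=t-x$ and write a prime for $d/d\tau$. The upstream end is $\tau=-\infty$.

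Let $P$ be the total stress: $P=p-\mu u_x/v$ for \eqref{NSF} and $P=p-\mu u_x$ for \eqref{NS}. Along a traveling wave $\bar U(\tau)$, the conservation of mass and momentum gives
\begin{equation}\label{ray}
v=v_+-m,\qquad u=m,\qquad P=p_++m,
\end{equation}
where $m(\tau)$ runs from $0$ to $m_*=v_+-v_-$. For \eqref{NSF} the remaining equations are
\begin{equation}\label{prof}
\mu(\theta)m'=vP-(\gamma-1)\theta,\qquad \kappa\theta'=v\bigl(\theta-\Theta(m)\bigr),\qquad \Theta(m):=\theta_++p_+m+\tfrac12m^2 .
\end{equation}
Here $\gamma p_+=v_+/M^2$ and $m_*=2v_+(1-M^{-2})/(\gamma+1)$. By Gilbarg's theorem \cite{Gil}, for $\kappa>0$ there is a connecting orbit from a node to a saddle, and it is unique up to translation.

In the following two cases the profile solves a scalar equation. With $g:=P-p$,
\begin{equation}\label{scalar}
m'=c(m)g(m),\qquad c=c_0/\mu .
\end{equation}
\begin{itemize}
\item[(I)] For \eqref{NSF} with $\kappa=0$, we have $\theta=\Theta(m)$, $c_0=v$ and $g=(\gamma+1)m(m_*-m)/(2v)$.
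\item[(II)] For \eqref{NS}, we have $c_0=1$ and $g=p_++m-p(v_+-m)$. We assume the chord condition $g>0$ on $(0,m_*)$.
\end{itemize}
In both cases
\begin{equation}\label{gm}
g_m(0)=1-w_+^2>0,\qquad g_m(m_*)=1-w_-^2<0 .
\end{equation}
The state $U(m)$ and the function $g(m)$ do not depend on the viscosity. Since $\theta$ and $v$ are strictly monotone in $m$, the viscosity may be prescribed as a function of $m$.

\subsection{Main results}
Let $\cL$ be the linearization about $\bar U$ in the frame of the shock, acting in $L^2(\R)$. An eigenvalue of $\cL$ is called \emph{unstable} if its real part is positive.

We call $\bar U$ \emph{nonlinearly unstable} if there is $\varepsilon_0>0$ with the following property. For every $k$ and every small $\varepsilon>0$ there is $\Phi_0\in H^\infty(\R)$ with $\|\Phi_0\|_{H^k}\le\varepsilon$ such that the solution with initial perturbation $\p_x\Phi_0$ exists up to a time $T\le C_k|\log\varepsilon|$ and satisfies
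\begin{equation}\label{escape}
\inf_{h\in\R}\|U(T,\cdot)-\bar U(h-\cdot)\|_{L^\infty}\ge\varepsilon_0 .
\end{equation}
These perturbations have zero mass and small anti-derivatives.

\begin{Thm}[Instability]\label{thm1}
Let $\gamma>1$ and $N\ge1$, and fix a shock of the ideal gas with $M^2\ge(\gamma+3)/2$. There are a real-analytic viscosity $\mu(\theta)$ on $(0,\infty)$, lying between two positive constants, and a number $\kappa_0>0$ such that the following holds for every $\kappa\in[0,\kappa_0]$. The viscous profile of \eqref{NSF} has at least $N$ unstable eigenvalues, and it is nonlinearly unstable.
\end{Thm}

Now keep the gas and the upstream state fixed, and let the Mach number vary. Write $s(M)$ for the speed and $\bar U_M$ for the profile, as a function of $s(M)t-x$.

\begin{Thm}[Galloping shocks]\label{thm2}
Let $\mu$ and $\kappa_0$ be given by Theorem~\ref{thm1} for a shock of Mach number $M_1$, and let $0<\kappa\le\kappa_0$. There are $M_c\in(1,M_1)$, $\omega_c>0$, a sequence $(M_j,\omega_j)\to(M_c,\omega_c)$, and strong solutions of \eqref{NSF} of the form
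\[
U_j(t,x)=\bar U_{M_j}(s_jt-x)+Z_j(t,s_jt-x),\qquad s_j=s(M_j),\qquad (t,x)\in\R^2 .
\]
Each $Z_j$ is $2\pi/\omega_j$-periodic and nonconstant in its first argument, and $\sup_t\|Z_j(t,\cdot)\|_{H^1}\to0$ as $j\to\infty$. The solution $U_j$ has the end states of $\bar U_{M_j}$, but its $L^\infty$ distance to the translates of $\bar U_{M_j}$ does not tend to zero as $t\to\infty$.
\end{Thm}

\begin{Thm}[Isentropic flow]\label{thm3}
There are smooth functions $p(v)$ and $\mu(v)$, with $p'<0$ and $\mu>0$, and a Lax shock satisfying the chord condition, such that the viscous profile of \eqref{NS} has an unstable eigenvalue and is nonlinearly unstable.
\end{Thm}

\begin{Rem}
The proof of Theorem~\ref{thm1} uses only the weaker condition $2(M^2-1)w_-/s>\gamma+1$. The viscosity is a small perturbation of a function that is constant except for one peak. The theorem does not decide the stability of strong shocks for constant or power-law viscosities. Nor do we determine whether the solutions in Theorem~\ref{thm2} are stable.
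\end{Rem}

\section{The eigenvalue problem}\label{sec3}
We first record the standard Fredholm properties of $\cL$.

\begin{Lem}\label{lem:fred}
For $\re\lambda>0$, the operator $\lambda-\cL$ is Fredholm of index zero. The unstable eigenvalues are isolated, their real parts are bounded above, and their eigenfunctions lie in $H^\infty$. If such a $\lambda$ is not an eigenvalue, then $(\lambda-\cL)^{-1}$ preserves $H^\infty$. For \eqref{NSF} with $\kappa>0$, the Fredholm property extends to $\re\lambda\ge0$, $\lambda\ne0$.
\end{Lem}

\begin{proof}
Since $s\ne0$, the equation $(\lambda-\cL)Z=G$ can be written as a first-order system in $\tau$ whose coefficients converge exponentially at both ends. An imaginary eigenvalue of a limiting matrix would give a plane wave $e^{\lambda t+ik\tau}$ of the equations linearized at a constant state. The energy identity excludes this for $\re\lambda>0$. When $\kappa>0$, strict dissipativity \cite{Kaw} excludes it also for imaginary $\lambda\ne0$. Hence $\lambda-\cL$ is Fredholm \cite{Pal}.

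The energy estimate shows that $\lambda-\cL$ is invertible when $\re\lambda$ is large. So the index is zero, and the eigenvalues are isolated by the analytic Fredholm theorem. Higher regularity follows from the first-order system.
\end{proof}

\subsection{Level-set reformulation}
In the rest of this section we consider cases (I) and (II). Both systems have the form $U_t+F_x=0$, with $F=(-u,P,Pu)$ in case (I) and $F=(-u,P)$ in case (II). For $P>0$ the definition of $P$ is equivalent to
\begin{equation}\label{clock}
\mu(\theta)\theta_t=G:=P\bigl(vP-(\gamma-1)\theta\bigr)\quad\text{in case (I)},\qquad
\mu(v)v_t=p(v)-P\quad\text{in case (II)}.
\end{equation}
Here we used $\theta_t=-Pu_x$ in case (I).

Let $\lambda\ne0$. As $\theta'$ and $v'$ do not vanish, a perturbation of $(v,u,\theta,P)$, respectively $(v,u,P)$, can be written uniquely as
\begin{equation}\label{ansatz}
e^{\lambda t}\Bigl[-\frac\xi\lambda(v,u,\theta,P)'+(\phi,\psi,0,\pi)\Bigr],
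\qquad\text{respectively}\qquad
e^{\lambda t}\Bigl[-\frac\xi\lambda(v,u,P)'+(0,\psi,\pi)\Bigr],
\end{equation}
where $\xi,\phi,\psi,\pi$ are functions of $\tau$. Thus $\xi/\lambda$ is the displacement of a level set of the variable on which $\mu$ depends.

Let $f$ be the corresponding perturbation of $U-F$. Since $U-F$ is constant along the profile, $f$ does not involve $\xi$. We define a matrix $S(m)$ and a row vector $r(m)$ as follows. In case (I),
\begin{equation}\label{fI}
\begin{gathered}
f=\bigl(\phi+\psi,\ \psi-\pi,\ m(\psi-\pi)-P\psi\bigr),\qquad Sf=(\phi,\psi,m\psi),\\
r\cdot f=\alpha\pi+\beta\phi,\qquad \alpha=\frac1P+\frac1g,\qquad\beta=\frac{P}{vg}.
\end{gathered}
\end{equation}
In case (II),
\begin{equation}\label{fII}
f=(\psi,\psi-\pi),\qquad Sf=(0,\psi),\qquad r\cdot f=\alpha\pi,\qquad\alpha=\frac1g,\qquad \phi=\beta=0 .
\end{equation}
The vector $f$ determines $(\phi,\psi,\pi)$. The functions $S$ and $gr$ are smooth on $[0,m_*]$ and independent of $\mu$.

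\begin{Lem}\label{lem:ode}
The linearized equations for \eqref{ansatz} are equivalent to
\begin{equation}\label{ode}
f'=\xi\,\bar U'-\lambda Sf,\qquad \xi'=-\lambda(\xi+r\cdot f).
\end{equation}
\end{Lem}

\begin{proof}
On perturbations, $\p_t$ acts as $\lambda+\p_\tau$ and $\p_x$ as $-\p_\tau$. The perturbation of $U$ is $Z=-\zeta\bar U'+Sf$, where $\zeta=\xi/\lambda$. The conservation laws give $\lambda Z+f'=0$, which is the first equation.

In case (I), the left side of \eqref{clock} is the time derivative of a primitive of $\mu$. The perturbation of this primitive is $-\zeta\mu\theta'=-\zeta G$. Hence
\[
-(\lambda+\p_\tau)(\zeta G)=-\zeta G'+G_v\phi+G_P\pi .
\]
Since $G=Pvg$, $G_v=P^2$ and $G_P=vg+vP$, this is $\zeta'+\lambda\zeta=-r\cdot f$.

In case (II) we have $\mu v'=-g$, and the same computation gives $(\lambda+\p_\tau)(\zeta g)=\zeta g'-\pi$.
\end{proof}

\subsection{Behavior at the two ends}
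Let $\ell$ be the left eigenvector of the Euler flux at $U_-$ for the speed $w_-$, normalized by
\begin{equation}\label{ell}
\ell\cdot Z=dp(U_-)Z+w_-\,du(U_-)Z .
\end{equation}
It measures the acoustic wave that approaches the shock from downstream.

\begin{Lem}\label{lem:ends}
Fix $a\in(0,m_*/2)$, and suppose that $\mu=1$ for $m\notin(a,m_*-a)$. There are a column vector $Y(\lambda)$ and a row vector $Y^*(\lambda)$, holomorphic near $\lambda=0$ and independent of $\mu$, such that
\begin{equation}\label{Y0}
Y(0)=\bigl(U(a)-U_+,\,1\bigr),\qquad Y^*(0)=\bigl(\ell,\ \ell\cdot(U_--U(m_*-a))\bigr),
\end{equation}
and the following holds. Let $\epsilon>0$, and let $\lambda\neq0$ satisfy $\re\lambda\ge\epsilon|\lambda|$ and be small in terms of $\epsilon$. Suppose that the solution $(f,\xi)$ of \eqref{ode} which equals $Y(\lambda)$ at $m=a$ is annihilated by $Y^*(\lambda)$ at $m=m_*-a$. Then $\lambda$ is an eigenvalue of $\cL$.
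\end{Lem}

\begin{proof}
With $\eta=g\xi$, system \eqref{ode} becomes
\[
\begin{pmatrix}f\\ \eta\end{pmatrix}'=A\begin{pmatrix}f\\ \eta\end{pmatrix},\qquad
A=\begin{pmatrix}-\lambda S&cU_m\\-\lambda gr&cg_m-\lambda\end{pmatrix}.
\]
The matrix $A$ converges exponentially to $A_+(\lambda)$ upstream and to $A_-(\lambda)$ downstream. On the two end intervals it is independent of $\mu$, up to a translation of $\tau$.

\medskip\noindent\textbf{Step 1.}
By \eqref{gm}, $A_+(0)$ has one positive eigenvalue, and the others vanish. Let $k_+(\lambda)$ be the continuation of the positive one, with holomorphic eigenvector $y_\infty(\lambda)$. For small $\lambda$, the matrix $e^{(A_+-k_+)t}$ is bounded for $t\ge0$. The Volterra equation
\[
y(\tau)=y_\infty+\int_{-\infty}^\tau e^{(A_+-k_+)(\tau-\sigma)}(A(\sigma)-A_+)y(\sigma)\,d\sigma
\]
therefore gives a solution $e^{k_+\tau}y$ that decays upstream and is holomorphic in $\lambda$. At $\lambda=0$ it is a multiple of $(\bar U-U_+,g)$. After normalization, its value at $m=a$ in the variables $(f,\xi)$ is $Y(\lambda)$.

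\medskip\noindent\textbf{Step 2.}
The matrix $A_-(0)$ has one negative eigenvalue and the kernel $\{\eta=0\}$. On the invariant subspace of $A_-(\lambda)$ that continues this kernel, we have $\eta=\lambda\,(gr)\cdot f/(cg_m)+O(\lambda^2)f$. There $A_-(\lambda)$ acts by
\[
f\mapsto-\lambda\bigl(\mathcal S f+O(\lambda)f\bigr),\qquad \mathcal Sf:=Sf-\frac{(gr)\cdot f}{g_m}\,U_m\quad\text{at }m=m_* .
\]
At $m=m_*$, the number $(gr)\cdot f$ is the perturbation of $P-p$ produced by $(\phi,\psi,\pi)$. Adding a multiple $h$ of $(U_m,P_m)$ leaves $f$ unchanged and adds $hg_m$ to the perturbation of $P-p$. Hence $\mathcal Sf$ is the perturbation with flux $f$ and no viscous stress. In other words, $\mathcal S=(I-F_E'(U_-))^{-1}$, where $F_E$ is the Euler flux.

The small eigenvalues of $A_-(\lambda)$ are thus $\lambda/(\sigma-1)+O(\lambda^2)$, where $\sigma$ runs through the distinct speeds $-w_-,0,w_-$, or $\pm w_-$ in case (II). Let $k_-(\lambda)$ be the one with $\sigma=w_->1$. It has a holomorphic left eigenvector $z_\infty(\lambda)$, whose $f$-component at $\lambda=0$ is $\ell$.

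The exponential convergence of $A$ dominates the growth of $e^{(A_--k_-)t}$ when $\lambda$ is small. So the Volterra equation
\[
z(\tau)=z_\infty+\int_\tau^\infty z(\sigma)(A(\sigma)-A_-)e^{(A_--k_-)(\sigma-\tau)}\,d\sigma
\]
gives a holomorphic solution $e^{-k_-\tau}z$ of the adjoint system. At $\lambda=0$ the quantity $\ell\cdot(f+\xi(U_--\bar U))$ is constant along solutions of \eqref{ode}. As a functional of $(f,\eta)$ it converges to $z_\infty(0)$, so it equals $z$. We take for $Y^*(\lambda)$ the value of the adjoint solution at $m=m_*-a$, in the variables $(f,\xi)$.

\medskip\noindent\textbf{Step 3.}
For $\lambda$ as in the statement, $k_-$ is the only eigenvalue of $A_-$ with nonnegative real part, and $\re k_->0$. The solutions that decay exponentially downstream thus form a hyperplane. The adjoint solution decays, so it annihilates this hyperplane and no other solution. Under the hypothesis, $(f,\eta)$ decays at both ends. Moreover $f\not\equiv0$, since otherwise $\xi\equiv0$ by \eqref{ode}. Hence $Z=-f'/\lambda$ is an eigenfunction.
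\end{proof}

\section{Concentrated viscosity and the limiting Evans function}\label{sec4}
\subsection{The concentration limit}
Fix points $0=m_0<m_1<\dots<m_J<m_{J+1}=m_*$ and weights $d_1,\dots,d_J>0$. Let $\rho\ge0$ be smooth and compactly supported with integral one, and put $\rho_L(m)=L\rho(Lm)$. For large $L$ we choose
\begin{equation}\label{muL}
\mu_L=1+L\,c_0(m)g(m)\sum_{j=1}^Jd_j\rho_L(m-m_j),
\end{equation}
and we set $\mu_L=1$ outside the range of the profile. By \eqref{scalar},
\begin{equation}\label{dtau}
d\tau=\frac{dm}{c_0g}+L\sum_jd_j\rho_L(m-m_j)\,dm .
\end{equation}
A particle thus spends a time $d_jL$ near the state $U(m_j)$.

Let $\mathcal T_j(\Lambda)$ be the flow, over the time $\Lambda\in\mathbb C$, of the frozen system
\[
\dot f=-S(m_j)f,\qquad \dot\xi=-\xi-r(m_j)\cdot f .
\]
By \eqref{fI} and \eqref{fII}, the first equation reads $\dot\phi=-\phi$, $\dot\psi=0$, $\dot\pi=\psi$. Therefore $\mathcal T_j(\Lambda)$ is given by
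\begin{equation}\label{slab}
\begin{gathered}
\phi\mapsto e^{-\Lambda}\phi,\qquad\psi\mapsto\psi,\qquad\pi\mapsto\pi+\Lambda\psi,\\
\xi\mapsto e^{-\Lambda}\xi-\alpha\bigl[(1-e^{-\Lambda})\pi+(\Lambda-1+e^{-\Lambda})\psi\bigr]-\beta\Lambda e^{-\Lambda}\phi ,
\end{gathered}
\end{equation}
with $\alpha,\beta$ evaluated at $m_j$. The passage from $m_j$ to $m_{j+1}$ is described by
\[
\mathcal C_j(f,\xi):=\bigl(f+\xi\,(U(m_{j+1})-U(m_j)),\ \xi\bigr).
\]
We define the entire function
\begin{equation}\label{D}
D(\Lambda):=(\ell,0)\;\mathcal C_J\,\mathcal T_J(d_J\Lambda)\,\mathcal C_{J-1}\cdots\mathcal T_1(d_1\Lambda)\,\mathcal C_0\begin{pmatrix}0\\1\end{pmatrix}.
\end{equation}

\begin{Prop}\label{prop:limit}
Suppose that $D\not\equiv0$ has $N$ distinct zeros in $\re\Lambda>0$. Then for all large $L$ the profile with viscosity $\mu_L$ has at least $N$ unstable eigenvalues.
\end{Prop}

\begin{proof}
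Choose $a$ with $a<m_1$ and $m_J<m_*-a$, and put $\lambda=\Lambda/L$. On $[a,m_*-a]$ we use $m$ as the independent variable. By \eqref{dtau}, system \eqref{ode} becomes
\[
f_m=\xi U_m-\Lambda b_LSf,\qquad \xi_m=-\Lambda b_L(\xi+r\cdot f),\qquad
b_L=\sum_jd_j\rho_L(m-m_j)+O(L^{-1}).
\]
The coefficients are bounded in $L^1$, uniformly in $L$ and locally uniformly in $\Lambda$. Between the peaks, the system differs from $f_m=\xi U_m$, $\xi_m=0$ by $O(L^{-1})$. The $j$th peak has width $O(L^{-1})$. Across it, the system differs from the frozen one, run at the rate $d_j\Lambda\rho_L$, by $O(L^{-1})$ in $L^1$.

Let $\mathcal M_L(\Lambda)$ be the transfer matrix from $a$ to $m_*-a$. Gronwall's inequality and \eqref{Y0} give
\[
Y^*(\Lambda/L)\,\mathcal M_L(\Lambda)\,Y(\Lambda/L)\longrightarrow D(\Lambda)
\]
locally uniformly. By Hurwitz's theorem, the left side vanishes near each of the $N$ zeros when $L$ is large. The corresponding numbers $\lambda=\Lambda/L$ tend to zero in a sector $\re\lambda\ge\epsilon|\lambda|$. They are eigenvalues by Lemma~\ref{lem:ends}.
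\end{proof}

\subsection{The ideal gas}
\begin{Prop}\label{prop:ideal}
In case (I), assume $M^2\ge(\gamma+3)/2$. Take $J=1$, $d_1=1$, and $m_1$ sufficiently close to $m_*$. Then $D\not\equiv0$, and $D$ has infinitely many zeros in $\re\Lambda>0$.
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1.}
In this step $P,v,g,\alpha,\beta$ are evaluated at $m_1$. After $\mathcal C_0$ we have $\xi=1$ and
\[
f=U(m_1)-U_+=(-m_1,\,m_1,\,Pm_1).
\]
By \eqref{fI} this means
\[
\psi=-\frac{p_+m_1}{P},\qquad \phi=-\frac{m_1^2}{P}.
\]
The map \eqref{slab} adds $(e^{-\Lambda}-1)\phi\,(1,0,0)-\Lambda\psi\,(0,1,m_1)$ to $f$. Put
\[
\Gamma:=\ell\cdot(U_--U(m_1)),\qquad H:=\ell\cdot(0,1,m_1).
\]
Then \eqref{slab} and \eqref{D} give
\begin{equation}\label{Dideal}
D(\Lambda)=a_0+a_1\Lambda+(b_0+b_1\Lambda)e^{-\Lambda},\qquad
a_1=\frac{p_+m_1}{P}(H+\alpha\Gamma),\qquad b_1=\frac{m_1^2\,\Gamma}{vg},
\end{equation}
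with real constants $a_0,b_0$.

\medskip\noindent\textbf{Step 2.}
Let $m_1\to m_*$. At $m_*$ we have $v_m=-1$, $u_m=1$ and $\theta_m=p_-$. So $dp(U_-)U_m=\gamma p_-/v_-=w_-^2$, and $\ell\cdot U_m=w_-^2+w_-$. With \eqref{gm} we find
\[
\frac\Gamma g\to\frac{w_-^2+w_-}{w_-^2-1}=\frac{w_-}{w_--1},\qquad \Gamma\to0,\qquad H\to w_- .
\]
Consequently
\[
a_1\to\frac{p_+m_*}{p_-}\,\frac{w_-^2}{w_--1}>0,\qquad b_1\to\frac{m_*^2}{v_-}\,\frac{w_-}{w_--1}>0 .
\]
Using $p_-/v_-=w_-^2/\gamma$, $\gamma p_+=v_+/M^2$ and the formula for $m_*$, we obtain
\begin{equation}\label{gain}
\frac{b_1}{a_1}\to\frac{m_*p_-}{v_-p_+w_-}=\frac{m_*w_-}{\gamma p_+}=\frac{2(M^2-1)}{\gamma+1}\,w_- .
\end{equation}
This limit exceeds one, because $2(M^2-1)\ge\gamma+1$ and $w_->1$. We fix $m_1$ so that $b_1>a_1>0$.

\medskip\noindent\textbf{Step 3.}
The function $a_1+b_1e^{-\Lambda}$ has the simple zeros
\[
\Lambda_k=\log(b_1/a_1)+(2k+1)\pi i,\qquad k\in\mathbb Z,
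\]
all in the right half-plane. On small circles of fixed radius about $\Lambda_k$, it differs from $D(\Lambda)/\Lambda$ by $O(1/|k|)$. Rouch\'e's theorem gives a zero of $D$ near $\Lambda_k$ for all large $|k|$.
\end{proof}

\subsection{The isentropic system}
In case (II) we are free to choose $g$. Let $g$ be smooth on $[0,m_*]$ and positive inside, with
\begin{equation}\label{gcond}
g(0)=g(m_*)=0,\qquad g_m(0)>0>g_m(m_*),\qquad g_m<1 .
\end{equation}
Take $v_+>m_*$ and $p_+>0$, and define $p(v_+-m)=p_++m-g(m)$. Then $w^2=1-g_m>0$, so $p$ extends to a smooth positive function on $(0,\infty)$ with $p'<0$. The end states form a Lax shock of speed one that satisfies the chord condition.

\begin{Prop}\label{prop:baro}
There are a function $g$ satisfying \eqref{gcond}, three points $m_j$ and three weights $d_j$, for which $D\not\equiv0$ has a zero in $\re\Lambda>0$.
\end{Prop}

\begin{proof}
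For small positive $\delta,\delta_1,g_3$ and large $d_1$, take
\[
\begin{gathered}
m_1=2,\qquad m_2=m_1+\delta_1,\qquad m_3=m_2+\delta,\qquad m_*=m_3+1,\qquad d_2=\tfrac14,\qquad d_3=1,\\
g(m_1)=1,\qquad g(m_2)=\tfrac12,\qquad g(m_3)=g_3,\qquad g_m(m_*)=-3 .
\end{gathered}
\]
These values are compatible with \eqref{gcond}. They give $w_-=2$ and $\ell=(-4,2)$. By \eqref{fII}, the map $\mathcal C_j$ over an interval of length $h$ is
\[
(\xi,\psi,\pi)\mapsto(\xi,\ \psi-h\xi,\ \pi-2h\xi).
\]
We follow $(\xi,\psi,\pi)$ through \eqref{D}. All limits below are locally uniform in $\re\Lambda>0$.

After $\mathcal C_0$ the vector is $(1,-2,-4)$. After $\mathcal T_1(d_1\Lambda)$ it is
\[
\bigl(2d_1\Lambda+2-e^{-d_1\Lambda},\ -2,\ -4-2d_1\Lambda\bigr).
\]
Divide by $2d_1\Lambda$ and let $d_1\to\infty$. The vector tends to $(1,0,-1)$, and $\mathcal C_1$ tends to the identity as $\delta_1\to0$. Next, $\mathcal T_2(\Lambda/4)$ produces $(X,0,-1)$, where
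\[
X(\Lambda)=2-e^{-\Lambda/4}.
\]
Then $\mathcal C_2$ produces $(X,-\delta X,-1-2\delta X)$. After $\mathcal T_3(\Lambda)$, the components $\psi$ and $\pi$ stay bounded as $g_3\to0$, while $g_3\xi$ tends to
\[
D_\delta(\Lambda):=(1+\delta X)(1-e^{-\Lambda})+\delta X\Lambda .
\]
Since $\ell\cdot(U_--U(m_3))=6$, we conclude that for fixed $\delta$,
\[
\frac{g_3D(\Lambda)}{2d_1\Lambda}\longrightarrow6D_\delta(\Lambda)\qquad\text{as }d_1\to\infty,\ \delta_1\to0,\ g_3\to0 .
\]

The function $D_0=1-e^{-\Lambda}$ has a simple zero at $2\pi i$, where $X=2+i$. By the implicit function theorem, $D_\delta$ has a zero
\[
\Lambda=2\pi i-2\pi i(2+i)\delta+O(\delta^2),\qquad\text{so that}\quad\re\Lambda=2\pi\delta+O(\delta^2).
\]
Fix a small $\delta$ for which this real part is positive, and apply Hurwitz's theorem.
\end{proof}

\section{Persistence under heat conduction}\label{sec5}
\begin{Prop}\label{prop:persist}
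Suppose that a profile of \eqref{NSF} with $\kappa=0$ and viscosity $\mu$ has $N$ distinct unstable eigenvalues. Then it has at least $N$ unstable eigenvalues in each of the following situations:
\begin{itemize}
\item[(a)] $\kappa=0$, and $\mu$ is replaced by a smooth function sufficiently close to it in $C^4_{\rm loc}$;
\item[(b)] $\mu$ is unchanged, and $\kappa>0$ is sufficiently small.
\end{itemize}
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1.}
In both situations the perturbed profiles, normalized by $m(0)=m_*/2$, converge to the original one in $W^{3,\infty}(\R)$. In (a) this follows from \eqref{scalar}, because the zeros of $g$ are simple.

In (b), \eqref{prof} is a slow-fast system with the normally hyperbolic critical curve $\theta=\Theta(m)$. By Fenichel's theorem \cite{Fen}, a neighborhood of the arc $0\le m\le m_*$ contains a locally invariant curve $\theta=\Theta_\kappa(m)$, with $\Theta_\kappa\to\Theta$ in $C^4$. This curve contains both equilibria, which do not depend on $\kappa$. The flow on it is a small $C^4$ perturbation of \eqref{scalar}, with the same two simple zeros. It therefore carries a connecting orbit, which is the profile by uniqueness, and this orbit converges as claimed.

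\medskip\noindent\textbf{Step 2.}
Let $Z=(\hat v,\hat u,\hat\theta)$ be a perturbation of $(v,u,\theta)$. Let $\hat P$ be the corresponding perturbation of $P=p+\mu u'/v$; it is a linear combination of $\hat v$, $\hat\theta$ and $\hat u'$. The eigenvalue equations are
\begin{gather*}
\lambda\hat v+\hat v'+\hat u'=0,\qquad \lambda\hat u+\hat u'-\hat P'=0,\\
\hat\theta'-\kappa(\hat\theta'/v)'=R-\kappa(\theta'\hat v/v^2)',\qquad R:=-\lambda\hat\theta+P\hat u'+u'\hat P .
\end{gather*}
Put $T_\kappa=(1-\kappa\p_\tau v^{-1})^{-1}$ and $T_0=I$. For $h\in H^1$ we have
\[
\re\langle h-\kappa(h/v)',h\rangle\ge(1-C\kappa)\|h\|_{L^2}^2 ,
\]
and the same bound holds for the adjoint. So $T_\kappa$ is uniformly bounded on $L^2$ for small $\kappa$. Furthermore $T_\kappa R-R=\kappa T_\kappa(R/v)'$, whence
\begin{equation}\label{Tk}
\|T_\kappa R-R\|_{L^2}\le C\kappa\|R\|_{H^1}.
\end{equation}

Define an operator pencil from $\mathcal X=H^1\times H^2\times H^1$ to $(L^2)^3$ by
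\[
\cP(\lambda)Z=\Bigl(\lambda\hat v+\hat v'+\hat u',\ \ \lambda\hat u+\hat u'-\hat P',\ \ \hat\theta'-T_\kappa\bigl[R-\kappa(\theta'\hat v/v^2)'\bigr]\Bigr).
\]
For $\kappa>0$ the range of $T_\kappa$ lies in $H^1$. So a nonzero element of the kernel of $\cP(\lambda)$ is an eigenfunction. Let $\cP_0$ be the unperturbed pencil. Since $\|R\|_{H^1}\le C\|Z\|_{\mathcal X}$, Step~1 and \eqref{Tk} show that $\cP(\lambda)\to\cP_0(\lambda)$ in operator norm, locally uniformly in $\lambda$.

\medskip\noindent\textbf{Step 3.}
Let $\cP_0(\lambda_0)Z_0=0$, with $\re\lambda_0>0$ and $Z_0\ne0$. By Lemma~\ref{lem:fred} there is an arbitrarily small closed disc about $\lambda_0$ on which $\cP_0$ is Fredholm of index zero, and on whose boundary it is invertible. For small perturbations $\cP$ has the same properties, with a uniform bound for $\cP^{-1}$ on the boundary.

Suppose that, along a sequence of perturbations tending to zero, $\cP$ has no kernel in the disc. Then $\cP^{-1}$ is holomorphic there, and the maximum principle bounds $\cP(\lambda_0)^{-1}$ uniformly. It follows that
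\[
Z_0=\cP(\lambda_0)^{-1}\bigl(\cP(\lambda_0)-\cP_0(\lambda_0)\bigr)Z_0\to0 ,
\]
a contradiction. Applying this to $N$ disjoint discs proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{sec6}
The passage to nonlinear instability follows Grenier \cite{Gre}.

\begin{Prop}\label{prop:nonlin}
A profile of \eqref{NSF} with $\kappa\ge0$, or of \eqref{NS}, is nonlinearly unstable if it has an unstable eigenvalue.
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1.}
Let $\sigma_*\in(0,\infty)$ be the supremum of the real parts of the unstable eigenvalues. Choose an eigenvalue $\lambda$ with $\re\lambda>\sigma_*/2$ and an eigenfunction $Z_{10}$, taken real if $\lambda$ is real. Put $Z_{01}=\overline{Z_{10}}$. For an integer $n$ to be fixed below, set
\[
U^a=\bar U+\sum_{1\le j+l\le n}\delta^{j+l}e^{(j\lambda+l\bar\lambda)t}Z_{jl},\qquad A(t):=\delta e^{t\re\lambda}.
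\]
Insert this into the equations in the frame of the shock and expand in powers of $\delta$. For $j+l\ge2$ we obtain
\[
(j\lambda+l\bar\lambda-\cL)Z_{jl}=G_{jl}',
\]
where $G_{jl}\in H^\infty$ is determined by the terms of lower order. Since $\re(j\lambda+l\bar\lambda)>\sigma_*$, Lemma~\ref{lem:fred} gives a unique solution $Z_{jl}\in H^\infty$. Uniqueness yields $Z_{lj}=\overline{Z_{jl}}$, so $U^a$ is real. Each $Z_{jl}$ is the derivative of an $H^\infty$ function, because $\cL$ is in divergence form.

There is $A_n>0$ with the following property. While $A(t)\le A_n$, the function $U^a$ lies in a fixed small $W^{4,\infty}$ neighborhood of $\bar U$ and solves the equations up to an error of size $C_nA(t)^{n+1}$ in $H^2$.

\medskip\noindent\textbf{Step 2.}
Let $U$ be the solution with $U(0)=U^a(0)$. We use the standard local theory and $H^2$ energy estimate for hyperbolic-parabolic systems \cite{Kaw}, in the variables $(v,u,\theta)$ or $(v,u)$. In this estimate, the terms containing third derivatives of the perturbation of $u$, and of $\theta$ if $\kappa>0$, are absorbed by the dissipation. It gives an energy $\mathcal E\simeq\|U-U^a\|_{H^2}^2$ with
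\[
\frac{d\mathcal E}{dt}\le K\mathcal E+C_nA(t)^{2n+2},\qquad \mathcal E(0)=0 .
\]
This holds as long as $\mathcal E$ is small and $A(t)\le A_n$, and $K$ does not depend on $n$.

Fix $n$ with $2(n+1)\re\lambda>K$. Then $\mathcal E\le C_nA(t)^{2n+2}$. By continuation, for any small fixed $A_0$, the solution exists until the time $T=\log(A_0/\delta)/\re\lambda$. At that time
\begin{equation}\label{atT}
U(T)-\bar U=2A_0\re\bigl(e^{iT\operatorname{Im}\lambda}Z_{10}\bigr)+O(A_0^2)\qquad\text{in }L^\infty .
\end{equation}

\medskip\noindent\textbf{Step 3.}
The functions $\re(e^{iT\operatorname{Im}\lambda}Z_{10})$ lie in a compact set of nonzero elements of an invariant subspace on which $\cL$ is injective. Since $\cL\bar U'=0$, they have $L^\infty$ distance at least some $c>0$ from the line $\R\bar U'$.

Suppose that $\|U(T)-\bar U(\cdot+h)\|_{L^\infty}\le cA_0$ in the moving frame. Then $h=O(A_0)$ by \eqref{atT}, so $\bar U(\cdot+h)-\bar U=h\bar U'+O(A_0^2)$. This contradicts \eqref{atT} when $A_0$ is small. Thus \eqref{escape} holds with $\varepsilon_0=cA_0$. The initial perturbation has an anti-derivative of size $O(\delta)$ in every $H^k$, and we take $\delta$ to be a small multiple of $\varepsilon$.
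\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Propositions~\ref{prop:limit} and \ref{prop:ideal} give a smooth viscosity $\mu_L(\theta)\ge1$, equal to one outside a compact interval, for which the profile with $\kappa=0$ has $N$ unstable eigenvalues. Extend $\mu_L$ by one to $\R$ and convolve it with a narrow Gaussian. The result $\mu$ is real-analytic, bounded, and at least one. It keeps $N$ unstable eigenvalues by Proposition~\ref{prop:persist}(a). Part (b), applied to this $\mu$, provides $\kappa_0$. Nonlinear instability follows from Proposition~\ref{prop:nonlin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Combine Propositions~\ref{prop:baro}, \ref{prop:limit} and \ref{prop:nonlin}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec7}
We now fix $\mu$, $\kappa>0$ and $U_+$, and write $\cL_M$ for the linearization about $\bar U_M$. We use three known facts.
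\begin{itemize}
\item[(F1)] For $M$ close to one, $\cL_M$ has no eigenvalue with $\re\lambda\ge0$, $\lambda\ne0$ \cite{HZ}.
\item[(F2)] Locally uniformly in $M>1$, there are $R,C>0$ such that $\|(\lambda-\cL_M)^{-1}\|_{H^1\to H^1}\le C$ for $\re\lambda\ge0$, $|\lambda|\ge R$. This is the high-frequency bound that follows from the damping estimates of \cite{MZ2,Zum}.
\item[(F3)] Locally uniformly in $M>1$, there is $r_0>0$ such that $\cL_M$ has no eigenvalue with $\re\lambda\ge0$, $0<|\lambda|\le r_0$.
\end{itemize}
Fact (F3) holds because the Evans function extends analytically to $\lambda=0$, continuously in $M$. It has a simple zero there if the profile is a transversal connection and the inviscid determinant is nonzero \cite{MZ1,Zum}. A planar connection from a node to a saddle is transversal. In the normalization of Section~\ref{sec2}, the inviscid determinant is a nonzero multiple of
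\[
\ell\cdot(U_--U_+)=m_*\Bigl(\frac{(\gamma-1)p_++p_-}{v_-}+w_-\Bigr)>0 .
\]

We also use the following bifurcation theorem.

\begin{Lem}[Ize \cite{Ize,IV}]\label{lem:ize}
Let $V=\bigoplus_{n=1}^{n_0}V_n$, where the $V_n$ are finite-dimensional complex spaces and the circle acts on $V_n$ by $e^{in\varphi}$. Let $b:V\times\R^2\to V$ be continuous and equivariant near $(0,q_0)$. Assume that $b(z,q)=B(q)z+o(|z|)$ uniformly in $q$, where $B=\bigoplus_nB_n$ is continuous, and that $B(q)$ is invertible for $q\ne q_0$ near $q_0$. If some $\det B_n$ has nonzero winding number about $q_0$, then zeros of $b$ with $z\ne0$ accumulate at $(0,q_0)$.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{thm2}]
\noindent\textbf{Step 1.}
We first find an isolated crossing of eigenvalues. Since $\mu$ is analytic, the stable manifold of the saddle in \eqref{prof} depends analytically on $M$. So do the coefficients of $\cL_M$, in the uniform norm. By Lemma~\ref{lem:fred} and a Lyapunov--Schmidt reduction, near any point $(\lambda_0,M_0)$ with $\re\lambda_0\ge0$, $\lambda_0\neq0$, the eigenvalues are the zeros of an analytic function of $(\lambda,M)$. This function does not vanish identically at $M=M_0$. Hence the eigenvalues are given by finitely many Puiseux series
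\begin{equation}\label{puiseux}
\lambda=h(z),\qquad M=M_0+z^k,
\end{equation}
with $h$ holomorphic near $z=0$.

Let $M_c$ be the infimum of the Mach numbers for which $\cL_M$ has an unstable eigenvalue. Instability is an open condition in $M$. By (F1) and Theorem~\ref{thm1}, we have $1<M_c<M_1$, and there is no unstable eigenvalue for $M\le M_c$. Set
\[
\mathcal Z:=\{(M,\omega):\ \omega>0,\ i\omega\text{ is an eigenvalue of }\cL_M\}.
\]
We claim that every point of $\mathcal Z$ with $M\le M_c$ is isolated in $\mathcal Z$.

Suppose not. By (F1)--(F3), the nonisolated points with $M\le M_c$ form a compact set. Take one, $(M_0,\omega_0)$, with the least $M_0$. For one of the series \eqref{puiseux} at $(i\omega_0,M_0)$, the function $\re h$ vanishes at a sequence of points tending to $0$ along a ray on which $z^k$ is real. By analyticity it vanishes on the whole line containing this ray, near $0$.

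By the reflection principle, $\re h$ is odd under the reflection in this line. The reflection preserves the set $\{z^k<0\}$. On that set $\re h\le0$, because there $M<M_c$. Hence $\re h=0$ on it. So $\mathcal Z$ contains an arc lying over an interval $(M_0-\epsilon,M_0)$, which contradicts the choice of $M_0$. This proves the claim.

Now take unstable eigenvalues along a sequence $M\downarrow M_c$. By (F2) and (F3), a subsequence converges to a nonzero eigenvalue of $\cL_{M_c}$. It must be imaginary, and by conjugation we may write it as $i\omega_c$ with $\omega_c>0$. By the claim, no eigenvalue near $i\omega_c$ is imaginary when $M\ne M_c$ is close to $M_c$. Therefore:
\begin{equation}\label{cross}
\parbox{0.84\textwidth}{the number of unstable eigenvalues near $i\omega_c$ is zero for $M$ slightly below $M_c$, and is a positive constant for $M$ slightly above $M_c$.}
\end{equation}
Put $q=(M,\omega)$ and $q_c=(M_c,\omega_c)$. By the claim and (F2), if $q\ne q_c$ is close to $q_c$, then none of the numbers $in\omega$, $n\ge1$, is an eigenvalue of $\cL_M$.

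\medskip\noindent\textbf{Step 2.}
We next set up the periodic problem. Write \eqref{NSF} as $U_t+F_E(U)_x=(\mathcal B(U)U_x)_x$. The first row and the first column of $\mathcal B$ vanish. Use $\omega t$ as the new time $t$, and $\omega(t-x/s)$ as the new variable $\tau$. The system becomes
\[
U_t=\bigl(-U+s^{-1}F_E(U)+\omega s^{-2}\mathcal B(U)U_\tau\bigr)_\tau .
\]
In this scaling the transport term in the mass equation does not depend on $q$. We look for $U=\bar U+Z$, with $\bar U$ the rescaled profile and $Z$ periodic in $t\in\T=\R/2\pi\mathbb Z$. The equation reads
\begin{equation}\label{per}
Z_t=\p_\tau\bigl(\mathcal A_qZ+\mathcal N_q(Z)\bigr).
\end{equation}
Here $\widetilde\cL_q:=\p_\tau\mathcal A_q$ is conjugate to $\omega^{-1}\cL_M$ by a dilation, and $\mathcal N_q$ is at least quadratic and has zero first component.

Let
\[
\mathcal X_0=H^1\times H^2\times H^2,\qquad \mathcal Y=H^1(\T;\mathcal X_0).
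\]
The space $H^1(\T;H^1(\R))$ is an algebra of bounded functions, on which smooth functions act smoothly by composition. So $\mathcal N_q$ is a smooth map from a ball in $\mathcal Y$ to $H^1(\T;H^1(\R))^3$. It is continuous in $q$, together with its derivative.

Fix a large $\sigma>0$, and put $K_n=(in+\sigma-\widetilde\cL_q)^{-1}$. The $H^1$ energy estimate gives, uniformly in $n\in\mathbb Z$,
\begin{equation}\label{maxreg}
\|K_n(G+\p_\tau\widetilde G)\|_{\mathcal X_0}\le C\bigl(\|G\|_{H^1}+\|\widetilde G\|_{H^1}\bigr)
\qquad\text{whenever the first component of }\widetilde G\text{ is zero}.
\end{equation}
The difference $\widetilde\cL_q-\widetilde\cL_{q'}$ maps $\mathcal X_0$ to right-hand sides of this form, with a norm that tends to zero as $q'\to q$. By the resolvent identity, the operators in \eqref{maxreg} are norm-continuous in $q$, uniformly in $n$.

In terms of Fourier coefficients in $t$, equation \eqref{per} follows from
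\begin{equation}\label{modes}
\begin{cases}
\mathcal A_qZ_0+\mathcal N_q(Z)_0=0,\\
(I-\sigma K_n)Z_n-K_n\p_\tau\mathcal N_q(Z)_n=0,\qquad n\ne0 .
\end{cases}
\end{equation}
We examine the linear part at $q=q_c$.
\begin{itemize}
\item The operator $\mathcal A_q:\mathcal X_0\to(H^1)^3$ is the linearized profile equation. By transversality it is onto, with kernel spanned by $\bar U'$. We restrict $Z_0$ to a fixed complement of this kernel.
\item For $n\ne0$, the operator $I-\sigma K_n=K_n(in-\widetilde\cL_q)$ is Fredholm of index zero on $\mathcal X_0$, by Lemma~\ref{lem:fred}. Its kernel is nontrivial exactly when $in\omega$ is an eigenvalue of $\cL_M$.
\item For large $|n|$, its inverse is $I+\sigma(in-\widetilde\cL_q)^{-1}$. This is uniformly bounded on $\mathcal X_0$, by (F2), \eqref{maxreg} and the identity $(in-\widetilde\cL_q)^{-1}=K_n+\sigma K_n(in-\widetilde\cL_q)^{-1}$.
\end{itemize}
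Thus \eqref{modes} is a Fredholm problem of index zero for real $Z$. It is $C^1$ in $Z$, continuous in $q$, and equivariant under translations in $t$.

\medskip\noindent\textbf{Step 3.}
An equivariant Lyapunov--Schmidt reduction turns \eqref{modes} into an equation $b(z,q)=0$ as in Lemma~\ref{lem:ize}. Here $V_n$ is the kernel of $in-\widetilde\cL_{q_c}$, and $B_n(q)$ is singular exactly when $in\omega$ is an eigenvalue of $\cL_M$. By Step~1, $B(q)$ is invertible for $q\ne q_c$ near $q_c$.

To compute the winding number of $\det B_1$, perform the same linear reduction with $i$ replaced by a nearby complex number $\zeta$. The resulting determinant is holomorphic in $\zeta$ and continuous in $q$. Its zeros are the numbers $\lambda_j(M)/\omega$, where the $\lambda_j(M)$ are the eigenvalues near $i\omega_c$, counted with algebraic multiplicity. Hence
\[
\det B_1(q)=e(q)\prod_j\bigl(i\omega-\lambda_j(M)\bigr),
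\]
where $e$ is continuous and does not vanish near $q_c$.

Consider a small rectangle about $q_c$ that is much thinner in $M$ than in $\omega$. The winding number of the product along its boundary is, up to sign, the difference between the numbers of unstable $\lambda_j(M)$ on the two sides $M=\text{const}$. It is nonzero by \eqref{cross}.

Lemma~\ref{lem:ize} now gives $q_j\to q_c$ and solutions $Z_j\to0$ of \eqref{per} in $\mathcal Y$. Each has a nonzero Fourier coefficient with $n\ne0$, so it is not independent of $t$. Undoing the scaling gives the solutions $U_j$.

Finally, suppose that the distance from $U_j(t)$ to the translates of $\bar U_{M_j}$ tends to zero. By periodicity it vanishes identically, so $U_j(t,x)=\bar U_{M_j}(h(t)-x)$ for some function $h$. The equation $v_t=u_x$ then forces $h'=s_j$. This makes $Z_j$ independent of $t$, a contradiction.
\end{proof}

\end{document}
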